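\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\calF}{\mathcal F}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Sha}{Sha}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\title{Rank stability in arbitrary extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite extension $L/K$ of number fields, we construct infinitely many abelian varieties $A$ over $K$ such that $A(L)=A(K)$ is infinite. The theorems of Koymans--Pagano, Alp\"oge--Bhargava--Ho--Shnidman and Zywina give stable positive rank for quadratic extensions. If one asks, as Zywina does, for elliptic curves of rank $1$, then root numbers obstruct some extensions. We give a group-theoretic condition on $L/K$ which, for totally real $K$, yields infinitely many elliptic curves with $E(L)=E(K)\cong\ZZ$. When the decomposition groups are cyclic, it is exactly the condition imposed by root numbers.
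\end{abstract}
\maketitle

\section{Introduction}

Let $L/K$ be a finite extension of number fields. The \emph{rank stability problem} asks for an abelian variety $A$ over $K$ with $\rank A(K)=\rank A(L)>0$. For quadratic extensions it was solved in the work on Hilbert's tenth problem: by Koymans and Pagano \cite{KP} for certain extensions $K(i)/K$, and by Alp\"oge, Bhargava, Ho and Shnidman \cite{ABHS} in general. Zywina then proved the following.

\begin{thm}[Zywina \cite{Z25}]\label{T:Z}
If $[L:K]=2$, then infinitely many elliptic curves $E/K$ satisfy $\rank E(K)=\rank E(L)=1$.
\end{thm}

He has since realized each rank up to $4$ over every number field \cite{Z26}. Our aim is to remove the hypothesis $[L:K]=2$. We first solve the rank stability problem with no condition on $K$ or $L$.

\begin{thm}\label{T:all}
For any finite extension $L/K$ of number fields, there are infinitely many abelian varieties $A$ over $K$, up to isogeny, such that $A(L)=A(K)$ and this group is infinite. For a suitable prime $\ell$, one can take $A$ of dimension $(\ell-1)^2$, with an action of $\ZZ[\zeta_\ell]$ over which $A(K)$ has rank $1$.
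\end{thm}

The conclusion of Theorem~\ref{T:Z} itself should fail for some extensions. For example, every elliptic curve over $\QQ$ has root number $+1$ over $\QQ(i,\sqrt{17})$. Let $G$ be the Galois group of the Galois closure of $L/K$. Let $\Pi$ be the set of nontrivial irreducible orthogonal constituents of the permutation representation of $G$ attached to $L$. We say that $L/K$ is \emph{unobstructed} if there are a finite set $S$ of finite places of $K$ and characters $\psi_v\colon D_v\to\{\pm1\}$ of their decomposition groups such that
\begin{equation}\label{E:tau}
\tau:=\bigoplus_{v\in S}\Ind_{D_v}^G\psi_v
\end{equation}
contains the trivial representation an odd number of times and each $\rho\in\Pi$ an even number of times.

\begin{thm}\label{T:ell}
Let $L/K$ be an unobstructed extension of number fields.
\begin{enumerate}
\item[(i)] If $K$ is totally real, then there are infinitely many elliptic curves $E/K$, with distinct $j$-invariants, such that $E(L)=E(K)\cong\ZZ$ and $\Sha(E/L)[2^\infty]$ is finite.
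\item[(ii)] For any $K$, there are infinitely many elliptic curves $E/K$, with distinct $j$-invariants, such that $E(L)=E(K)$ and the $2^\infty$-Selmer groups over $K$ and $L$ both have corank $1$.
\end{enumerate}
\end{thm}

An extension is unobstructed if $|G|$ is odd, if $G$ is $2$-transitive and contains a permutation with an odd number of cycles, or if some $D_v$ is transitive. The last case includes all extensions of prime degree. If all the $D_v$ are cyclic and $L/K$ is obstructed, then the parity conjecture for Artin twists rules out $\rank E(K)=\rank E(L)=1$, cf.~\S\ref{SS:root}.

The statement one would most like is Theorem~\ref{T:all} with $A$ an elliptic curve, and we do not prove it. In an example such as $\QQ(i,\sqrt{17})/\QQ$ it should require rank at least $2$, while the points in Theorem~\ref{T:ell}(i) are Heegner points. In Theorem~\ref{T:ell}(ii) the rank is $1$ provided that $\Sha(E/K)[2^\infty]$ is finite.

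\subsection{Our curves}
For an odd prime $\ell$, let $J_n$ be the Jacobian of the curve
\[
n\,y^\ell=x(1-x).
\]
Up to a change of variables, such curves are used in \cite{ABHS}. When $n=t(1-t)$ there is a point $(t,1)$. We choose $t$ so that $J_n$ has only three bad primes outside a fixed set, and we perform a $(1-\zeta_\ell)$-descent over the larger field. The Frobenius classes of the three primes must be prescribed in a nonabelian extension. We deduce this from Kai's theorem on linear patterns of primes \cite{Kai}, using that $n$ matters only modulo $\ell$-th powers.

For Theorem~\ref{T:ell} we use quadratic twists of elliptic curves with square discriminant. We twist by characters that leave the $2$-Selmer group unchanged, and we lower the $2^\infty$-Selmer corank through higher Cassels--Tate pairings.

\subsection{Technical results}
In the next three theorems $L/K$ is Galois with group $G$.

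\begin{thm}\label{T:jac}
Suppose that $K$ is totally imaginary and $G\neq1$. Let $\ell>\max(|G|,5)$ be a rational prime that splits completely in $L$. Put $F:=K(\zeta_\ell)$ and $M:=L(\zeta_\ell)$. Then there is an $n\in F^\times$ such that $J_n(M)=J_n(F)$ has rank $1$ over $\ZZ[\zeta_\ell]$. One can require $J_n$ to have a bad prime of arbitrarily large residue characteristic.
\end{thm}

Now let $E/K$ be an elliptic curve with $E(L)[2]=0$. Let $X(E/L)$ be the Pontryagin dual of $\Sel_{2^\infty}(E/L)$ tensored with $\QQ_2$. Let $\Sigma$ be a finite set of places containing those that divide $2\infty$, ramify in $L$ or are bad for $E$. A place $v\notin\Sigma$ is \emph{silent} if it splits completely in $L$ and its Frobenius has order $3$ on $E[2]$. Let $\Gamma$ be the Galois group of the maximal abelian pro-$2$ extension of $K$ that is split at $\Sigma$ and ramified only at silent places. Put $\Lambda:=\ZZ_2[[\Gamma]]$. We write $\theta(\chi)$ for the value of $\theta\in\Lambda$ at a character $\chi$.

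\begin{thm}\label{T:twist}
Suppose that $E$ has no complex multiplication, and take $\theta\in\Lambda$ with $\theta(1)\neq0$. Then there is a character $\chi\colon\Gamma\to\{\pm1\}$ with $\theta(\chi)\neq0$ such that $X(E^\chi/L)$ has no nonzero $G$-invariant alternating form.
\end{thm}

\begin{thm}\label{T:parity}
Suppose that $E$ has square discriminant and that each finite place $v$ of $K$ ramified in $L$ is of one of the following types.
\begin{enumerate}
\item[(a)] We have $v\nmid2$, the reduction is good, and $E(K_v)[2]=0$.
\item[(b)] We have $v\mid2$, the reduction $\widetilde E$ is good and ordinary, and the ordinary filtration of $E[2^m]$ splits over $K_v$, where $2^m$ kills the $2$-primary torsion of $\widetilde E$ over the residue field of $L$.
\item[(c)] Over $K_v$, the curve $E$ is the twist of a Tate curve by a character $\psi$ with $\psi^2=1$.
\end{enumerate}
Then $(-1)^{\langle\rho,X(E/L)\rangle}=w(E,\rho)$ for every orthogonal representation $\rho$ of $G$.
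\end{thm}

Several ideas in these proofs come from elsewhere. Twisting at silent places is due to Mazur and Rubin \cite{MR}, and its effect on Heegner points was exploited by Kriz and Li \cite{KL}. Expressing an alternating sum of higher pairings over a cube of twists as a Frobenius symbol is Smith's method \cite{Smi}. The symbol in Lemma~\ref{L:moment} is modelled on the one Morgan \cite{Mor} uses for the first pairing. Chevalley--Warning arguments for the values of group ring elements occur in recent $2$-converse theorems, see \cite[\S2]{BT}. The proof of Theorem~\ref{T:parity} uses quadratic forms on local cohomology as in \cite{PR} and \cite{KMR}.

\subsection{Notation}
We write $G_k$ for the absolute Galois group of a field $k$, $M^\vee$ for the Cartier dual of a finite Galois module, and $h^i$ for $\dim H^i$. The $2$-adic Tate module of $E$ is $T$, and $V:=T\otimes\QQ_2$. Bloch--Kato local conditions are denoted by $H^1_f$. We compare complex and $2$-adic representations through a fixed isomorphism $\mathbb C\cong\overline{\QQ}_2$.

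\section{Background}

\subsection{Three primes}
Let $F$ be a totally imaginary number field. Let $\nu$ be the von Mangoldt function on $\OO_F$ multiplied by the residue of $\zeta_F$ at $1$. We use the following theorem of Kai \cite[Theorem~1.1 and \S12]{Kai}. Let $f_1,\dots,f_r\in\OO_F[X_1,\dots,X_d]$ have degree $1$ and pairwise independent linear parts, and let $\mathcal C\subset(F\otimes\mathbb R)^d$ be a bounded convex body. As $N\to\infty$, the average of $\prod_i\nu(f_i)$ over $\OO_F^d\cap N\mathcal C$ tends to $\prod_\p\beta_\p$. Here $\beta_\p$ is $(1-|\OO_F/\p|^{-1})^{-r}$ times the probability that no $f_i$ vanishes modulo $\p$.

\begin{lemma}\label{L:three}
Let $\Omega/F$ be a finite Galois extension with group $H$, and let $\mathfrak f$ be the conductor of its maximal abelian subextension. Take conjugacy classes $C_1,C_2,C_3\subseteq[H,H]$, a nonzero ideal $\m\subseteq2\mathfrak f$, and a nonzero $m\in\m$. Let $x_0,y_0\equiv1\pmod{\mathfrak f}$ be prime to $\m$. Then there are $x\equiv x_0$, $y\equiv y_0$ and $w\equiv1\pmod\m$ in $\OO_F$ such that $x$, $y$ and $mx+w^\ell y$ generate prime ideals with Frobenius classes $C_1$, $C_2$ and $C_3$.
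\end{lemma}
\begin{proof}
Put $\delta_i:=|C_i|/|[H,H]|$ and fix an integer $s>(\delta_1\delta_2\delta_3^2)^{-1}$. Let $Q$ be a positive integer divisible by $m$ and $(s+2)!$. Consider the pairwise independent forms
\[
x,\qquad y,\qquad z_k:=mx+(1+kQ)^\ell y\quad(1\le k\le s)
\]
on the class $(x_0,y_0)$ modulo $\m$. Every $\beta_\p$ is positive. Let $\EE_N$ be the average over the pairs of size at most $N$ in this class at which all the forms are prime, weighted by the product of the values of $\nu$. All these primes have Frobenius in $[H,H]$.

Let $\alpha,\beta$ be class functions on $H$ bounded by $1$, where $\alpha$ has mean zero on each coset of $[H,H]$. We evaluate them on primes through Frobenius. We claim that for any two distinct forms $X,Y$ in our list,
\begin{equation}\label{E:pair}
\EE_N\,\alpha(X)\beta(Y)\to0.
\end{equation}
Take $X,Y$ as coordinates and split into classes modulo $W=r!$ with $r$ large. By Kai's theorem we may discard the classes on which some form is not prime to $W$, and approximate the region by products of boxes. Put $\nu_W:=\nu\cdot\prod_{\p\mid W}(1-|\OO_F/\p|^{-1})$. On the remaining classes, the product of $\nu_W$ over a fixed system of pairwise independent forms has limiting average $\prod_{\p\nmid W}\beta_\p$, which tends to $1$ uniformly as $r\to\infty$.

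Write the product of $\nu_W$ over the forms other than $X,Y$ as $1+g(X,Y)$. By Cauchy--Schwarz, used twice, the fourth power of the absolute value of the average of $(\alpha\nu_W)(X)(\beta\nu_W)(Y)g(X,Y)$ is at most a constant times the average of
\[
\nu_W(X)\nu_W(X')\nu_W(Y)\nu_W(Y')\,g(X,Y)g(X',Y)g(X,Y')g(X',Y').
\]
The forms occurring here are pairwise independent, since each form in $g$ involves both coordinates. On expanding, we see that the limit of this average tends to $0$ as $r\to\infty$.

What remains is the product of the averages of $\alpha\nu_W$ and $\beta\nu_W$, each over a box and a residue class. The first tends to $0$ by the Hecke--Chebotarev equidistribution theorem. Indeed, $\alpha$ is a combination of irreducible characters $\rho$ of degree greater than $1$, and $L(s,\rho\otimes\lambda)$ is holomorphic and nonzero on $\operatorname{Re}s\ge1$ for every unitary Hecke character $\lambda$. This proves (\ref{E:pair}).

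Apply (\ref{E:pair}) with $\alpha_i:=1_{C_i}-\delta_i1_{[H,H]}$. The probability that $x$ and $y$ have classes $C_1$ and $C_2$ tends to $\delta_1\delta_2$, and
\[
\EE_N\Big(\frac1s\sum_k\alpha_3(z_k)\Big)^2\le\frac1s+o(1).
\]
If the lemma failed, the left side would be at least $\delta_1\delta_2\delta_3^2-o(1)$, contrary to the choice of $s$.
\end{proof}

\subsection{Descent on $J_n$}\label{SS:descent}
Put $\pi:=1-\zeta_\ell$, and let $k$ be a number field or a completion of one, with $\zeta_\ell,n\in k$. The group $J_n[\pi]$ has order $\ell$ and is $k$-rational. By \cite{Sch}, evaluation of the function $x^2$ on divisors gives the Kummer embedding $J_n(k)/\pi\hookrightarrow k^\times/k^{\times\ell}$. Since $x^2/(ny^\ell)=x/(1-x)$ has value $-1$ at infinity, this embedding satisfies
\begin{equation}\label{E:kummer}
(x,y)-\infty\longmapsto x^2/n\qquad(x\neq0).
\end{equation}
In particular its image contains $n$.

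If $k$ is local, the image is its own orthogonal complement for the Hilbert symbol. This follows from Tate duality, since the dual isogeny $\bar\pi$ is a unit times $\pi$. Suppose that the residue characteristic is not $\ell$. If $\ell$ divides the valuation of $n$, the reduction is good and the image consists of the unit classes. Otherwise the image is $\langle n\rangle$.

\subsection{The Cassels--Tate pairing}\label{SS:CT}
We recall three results of Morgan and Smith \cite{MS}. Let $0\to M_1\to M\to M_2\to0$ be an exact sequence of finite Galois modules over a number field. Give $M$ local conditions, and give $M_1$ and $M_2$ their preimages and images. By \cite[Theorem~1.3]{MS} there is a pairing
\[
\CT\colon\Sel M_2\times\Sel M_1^\vee\to\QQ/\ZZ
\]
whose left kernel is the image of $\Sel M$. It is natural in the sequence. Passing to the dual sequence exchanges its two arguments, with no sign.

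It is computed as follows \cite[Definition~3.2]{MS}. For cocycles $u$ and $u'$, lift $u$ to a cochain $\tilde u$ in $M$ and write $d\tilde u\cup u'=d\epsilon$. Choose local cocycles $u_v$ in $M$ that lift $u$ and satisfy the local conditions. Then
\begin{equation}\label{E:CT}
\CT(u,u')=\sum_v\inv_v\big((\tilde u-u_v)\cup u'-\epsilon\big).
\end{equation}

Finally, let $N$ be a $2$-adic Galois lattice with a perfect alternating pairing to $\ZZ_2(1)$ and self-dual local conditions. Flach's nondegenerate pairing on its Selmer group modulo divisible elements is alternating if the pairing on $N/2N$ has an invariant quadratic refinement \cite[Theorem~1.7 and the remark after it]{MS}.

\subsection{Root numbers}\label{SS:root}
Let $\rho$ be orthogonal. The local root number $w_v(E,\rho)$ equals $\det\rho(-1)$ if the reduction is good. If $E$ is the twist of a Tate curve by $\psi$, then by \cite[Theorem~2]{Roh},
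\begin{equation}\label{E:root}
w_v(E,\rho)=\det\rho(-1)\,\psi(-1)^{\dim\rho}(-1)^{\langle\rho,\psi\rangle}.
\end{equation}
If $D_v$ is cyclic, then $w_v(E,\rho)$ depends only on $\dim\rho$ and $\det\rho$, because $w_v(E,\chi\oplus\bar\chi)=1$.

We have $(-1)^{\dim\rho^g}=(-1)^{\dim\rho}\det\rho(g)$ for $g\in G$. So a sign that is multiplicative in $\rho$ and depends only on $\dim\rho$ and $\det\rho$ is a product of the signs $(-1)^{\dim\rho^g}$. If all the $D_v$ are cyclic, it follows that $w(E,\rho)=(-1)^{\langle\rho,\tau\rangle}$ for some $\tau$ as in (\ref{E:tau}). In that case, a curve with $w(E)=-1$ and $w(E,\rho)=1$ for all $\rho\in\Pi$ exists only if $L/K$ is unobstructed.

\section{Proof of Theorem~\ref{T:jac}}

We have $\Gal(M/K)=G\times\Delta$, where the cyclotomic character $\omega$ identifies $\Delta$ with $\FF_\ell^\times$. The algebra $R:=\FF_\ell[G]$ is semisimple. Let $R_0$ be its augmentation ideal. We give $R$ the symmetric form for which $G$ is an orthonormal basis.

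Let $m_0$ be a positive integer divisible by $\ell^2$ and by twice the conductor of the maximal abelian subextension of $M/F$. At a place dividing $m_0$, any element congruent to $1$ modulo $m_0$ is an $\ell$-th power. Fix a rational prime $p\equiv1\pmod{m_0}$ that splits completely in $M$.

For an id\`ele $\mathbf n=(n_v)$ of $F$, let $\Sel(\mathbf n)\subseteq M^\times/M^{\times\ell}$ consist of the classes that lie in the Kummer image of $J_{n_v}(M_w)$ for all $v$ and $w\mid v$. It is a finite $R$-module.

\subsection{The initial Selmer group}
\begin{lemma}\label{L:initial}
We have $\Sel(p)=S_0\oplus\langle p\rangle\oplus W_1\oplus\dots\oplus W_r$, where $S_0\cong R_0^3$ and each $W_j$ is isomorphic to a nondegenerate submodule of $R$.
\end{lemma}
\begin{proof}
The curve defining $J_p$ is defined over $\QQ$, so $\Delta$ acts on $\Sel(p)$. Let $\Sel^i$ be the $\omega^i$-eigenspace, and let $U$ be a nontrivial simple $R$-module. By \S\ref{SS:descent}, the groups $\Hom_G(U,\Sel^i)$ and $\Hom_G(U^*,\Sel^{1-i})$ are a Selmer group over $K$ and its dual Selmer group. Neither coefficient module has global invariants.

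We compare them by the Greenberg--Wiles formula. At a finite place not dividing $\ell$, the local condition has dimension $h^0$, so there is no contribution. Each complex place contributes $-\dim U$. At each of the $[K:\QQ]$ places above $\ell$, we have $K_v=\QQ_\ell$ and $U$ is locally trivial. Its contribution is therefore $e_i\dim U$ for an integer $e_i$ that depends only on $i$. Hence
\[
\dim\Hom_G(U,\Sel^i)-\dim\Hom_G(U^*,\Sel^{1-i})=\tfrac12[K:\QQ](2e_i-1)\dim U.
\]
The coefficient of $\dim U$ is a nonzero integer independent of $U$. There are $(\ell-1)/2\ge3$ pairs $\{i,1-i\}$. So the nontrivial part of $\Sel(p)$ has the form $R_0^a\oplus W\oplus W^*$ with $a\ge3$. The trivial part contains the nonzero class $p$.

Both $R_0$ and $R^G$ are nondegenerate. A simple submodule $U\subseteq R$ is either nondegenerate, and then self-dual, or isotropic and contained in a nondegenerate submodule isomorphic to $U\oplus U^*$. The lemma follows.
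\end{proof}

We may assume that $r\ge1$, by allowing $W_1=0$.

\subsection{The auxiliary primes}
Let $\p\nmid\ell$ be a prime of $F$ that splits completely in $M$. Choose a uniformizer $\varpi$ and a unit $\varepsilon$ of $F_\p$ that is not an $\ell$-th power. After choosing a prime above $\p$, we have
\[
\bigoplus_{w\mid\p}M_w^\times/M_w^{\times\ell}=R\varpi\oplus R\varepsilon.
\]
The sum of the Hilbert symbols is the tensor product of the form on $R$ with the Hilbert symbol of $F_\p$.

\begin{lemma}\label{L:cut}
Suppose that $n_\p$ is a unit and that $\Sel(\mathbf n)$ has image $I\varepsilon$ at $\p$, with $I\subseteq R$ nondegenerate. Then replacing $n_\p$ by a suitable uniformizer replaces $\Sel(\mathbf n)$ by the kernel of its localization at $\p$.
\end{lemma}
\begin{proof}
Let $Z$ be the image at $\p$ of the Selmer group with no condition above $\p$. It is isotropic by reciprocity, and $Z\cap R\varepsilon=I\varepsilon$. So $Z/I\varepsilon$ is the graph of a linear map from a subspace of $I^\perp$ to $R/I\cong I^\perp$. If $Z$ meets $R(\varpi+s\varepsilon)$ nontrivially, then $s\in\FF_\ell$ is an eigenvalue of this map. There are at most $|G|<\ell$ eigenvalues. Take $n_\p=\varpi\varepsilon^s$ for any other $s$.
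\end{proof}

By Kummer theory and the Chebotarev density theorem, every $R$-linear map $\Sel(p)\to R$ is the localization at infinitely many $\p$. Choose $\p_j\nmid pm_0$ whose localization is the projection to $W_j$ followed by an embedding with nondegenerate image. Then choose $\p_j'$ with the inverse Frobenius in the compositum of $M(\Sel(p)^{1/\ell})$ and the ray class field of $F$ modulo $m_0$. We take all these primes to have distinct, arbitrarily large residue characteristics. We have $\p_j\p_j'=(\mu_j)$ with $\mu_j\equiv1\pmod{m_0}$.

Apply Lemma~\ref{L:cut} to $\p_1,\p_1',\dots,\p_r,\p_r'$ in turn, starting from $\mathbf n=p$. At $\p_j'$ we have $I=0$. We arrive at an id\`ele $\mathbf n$ with
\[
\Sel(\mathbf n)=S_0\oplus\langle p\rangle.
\]

\subsection{A choice of $n$ and a descent}
Put $\Omega:=M(S_0^{1/\ell})$. The group $\Gal(\Omega/M)$ has no $G$-coinvariants, so it lies in the commutator subgroup of $\Gal(\Omega/F)$. The three projections $S_0\cong R_0^3\to R_0\subseteq R$ define three distinct conjugacy classes $C_1,C_2,C_3$ in it.

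Put $m:=pm_0^\ell\prod_j\mu_j$ and $\m:=(pm_0\prod_j\mu_j)$. Choose $x_0,y_0\equiv1\pmod{m_0}$, prime to $\m$, such that
\begin{itemize}
\item $y_0$ fails to be an $\ell$-th power at exactly one place above $p$;
\item $mx_0/y_0\in n_vF_v^{\times\ell}$ for all $v\mid p\prod_j\mu_j$.
\end{itemize}
Take $x,y,w$ from Lemma~\ref{L:three}, and let $\q_1,\q_2,\q_3$ be generated by $x$, $y$ and $z:=mx+w^\ell y$. Define
\[
t:=mx/z,\qquad n:=t(1-t)=mxyw^\ell/z^2.
\]
At the places dividing $\m$, the elements $n$ and $n_v$ agree modulo $\ell$-th powers. At $\q_1,\q_2,\q_3$, the valuations of $n$ are $1,1,-2$ modulo $\ell$. Elsewhere they are divisible by $\ell$. So $\Sel(n)$ and $\Sel(\mathbf n)$ have the same local conditions away from the $\q_i$.

The product formula for the Hilbert symbol $(p,y)$ shows that $p$ is not an $\ell$-th power at $\q_2$. Hence the localization $\Sel(\mathbf n)\to R^3$ at the $\q_i$ is injective, and its image has codimension $2$.

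Take $\alpha\in\Sel(n)$. By reciprocity, its vector of valuations above the $\q_i$ is orthogonal to that image. Suppose the vector is zero. Then $\alpha\in\Sel(\mathbf n)$. Also $\alpha$ is trivial above each $\q_i$, being a unit class in $\langle n\rangle$. So $\alpha=1$. Therefore
\[
\dim J_n(M)/\pi\le\dim\Sel(n)\le2.
\]
By (\ref{E:kummer}), the points $(1,0)-\infty$ and $(t,1)-\infty$ map to $1/n$ and $t/(1-t)$. These classes are independent, as their valuations at $\q_1$ and $\q_2$ show. Since $J_n[\pi]$ has order $\ell$, both $J_n(F)$ and $J_n(M)$ have rank $1$ over $\ZZ[\zeta_\ell]$.

At the places of $M$ above $p$ and $\p_1$, inertia acts through all of $\mu_\ell$ on the torsion prime to the residue characteristic. Hence $J_n(M)_{\rm tors}=J_n[\pi]$. For $P\in J_n(M)$, the map $g\mapsto gP-P$ is thus a homomorphism $G\to J_n[\pi]$, and so it is zero. We conclude that $J_n(M)=J_n(F)$. The prime $\p_1$ is bad for $J_n$. \qed

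\section{Proof of Theorem~\ref{T:twist}}

\subsection{Silent places}
Fix $\sigma\in G_L$ of order $3$ on $E[2]$. In this section a \emph{lattice} is a $G_K$-stable lattice in the tensor product of $V$ with a $\QQ_2$-representation of $G$. Let $N$ be a lattice and $M$ a finite $\Lambda$-module. Every composition factor of $N\otimes M$ or of its dual is $E[2]$, both over $L$ and at a silent place. So these modules have no global invariants and no cohomology at silent places.

\begin{lemma}\label{L:chars}
Take $m\ge2$ and a finite set $\Sigma'\supseteq\Sigma$ for which $\OO_{K,\Sigma'}$ is a PID. Let $K_m$ be generated by all $2^m$-th roots of the $\Sigma'$-units. Some $\phi_0\in G_L$ is trivial on $K_m$ and has order $3$ on $E[2]$. If $q\notin\Sigma'$ is silent and splits completely in $K_m$, then there is a surjection $\psi\colon\Gamma\to\ZZ/2^m$ that is trivial at $\Sigma'$, totally ramified at $q$ and unramified elsewhere.
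\end{lemma}
\begin{proof}
Since $K_m/K$ is a Galois $2$-extension, a suitable power of $\sigma$ serves as $\phi_0$. The maximal abelian extension of conductor dividing $q$ that is split at $\Sigma'$ has group $(\OO_K/q)^\times/\OO_{K,\Sigma'}^\times$. This group surjects onto $\ZZ/2^m$.
\end{proof}

\subsection{A minimal twist}
Among the quadratic characters with $\theta(\chi)\ne0$, choose one that minimizes $\dim X(E^\chi/L)$. Twist $E$ and $\theta$ by it and enlarge $\Sigma$. We may thus assume that it is trivial. Suppose, for a contradiction, that $X:=X(E/L)$ has a nonzero invariant alternating form.

The space $X$ is dual to $H^1_f(L,V)$, so its identity map defines a class in $H^1_f(K,V\otimes X)$. Since $\sigma-1$ is invertible on every lattice, this class has a unique cocycle $x$ with $x(\sigma)=0$. Let $N$ be the $\ZZ_2$-span of the values of $x$. It is $G_K$-stable. By Serre's open image theorem, every subrepresentation of $V\otimes X$ has the form $V\otimes X'$. Our class is nonzero in each nonzero quotient, so $N$ is a lattice. Moreover,
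\begin{equation}\label{E:min}
\text{for every $n\in N$, the values of $x-dn$ generate $N$.}
\end{equation}
Indeed, their span is a lattice containing $(\sigma-1)n$, hence $n$.

A suitable multiple of the product of the Weil pairing with the form on $X$ is a surjective \emph{symmetric} pairing $b\colon N\otimes N\to\ZZ_2(1)$. Each $H^1_f(K_v,N)$ is isotropic for it, because $H^2(K_v,\ZZ_2(1))$ is torsion-free.

For a lattice $N'$, write $\Sel(N')$ for the Bloch--Kato Selmer group of $N'\otimes\QQ_2/\ZZ_2$. Form the direct limit of these groups over the multiquadratic fields cut out by $\Gamma$. Its $\chi$-eigenspace is $\Sel(N'\otimes\chi)$, since $\Sigma$ splits, there are no global invariants, and silent places have no cohomology. By Nakayama's lemma its dual is a finitely generated $\Lambda$-module. If $\Sel(N')$ has corank $r$, the $r$-th Fitting ideal of this module contains an element $g$ with $g(1)\neq0$. Whenever $g(\chi)\neq0$, the corank of $\Sel(N'\otimes\chi)$ is at most $r$. If it equals $r$, then $g(\chi)$ kills the quotient by the divisible part.

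Multiply $\theta$ by these elements $g$, for $N$ and for one lattice attached to each irreducible $\QQ_2$-representation of $G$. If now $\theta(\chi)\neq0$, then no multiplicity in $X(E^\chi/L)$ exceeds that in $X$. By minimality they are all equal. Therefore
\begin{equation}\label{E:div}
\theta(\chi)\Sel(N\otimes\chi)\text{ is divisible for every quadratic character $\chi$ of $\Gamma$.}
\end{equation}

\subsection{The pairing as a measure}
Let $I\subset\Lambda$ be the augmentation ideal, and let $\iota$ be the involution induced by inversion on $\Gamma$. Fix a decomposition group at each $v\in\Sigma$. If $B$ is a finite $\Lambda$-algebra, then $G_K$ acts on $B$ through $\Gamma$, and these decomposition groups act trivially.

\begin{lemma}\label{L:lift}
There is a finitely generated $\iota$-stable ideal $J\subseteq I$, containing $\theta-\theta(1)$, with the following property. For the finite $\Lambda/J$-algebras $B$ there are compatible classes $x_B\in H^1(K,N\otimes B)$. They are unramified outside $\Sigma$, restrict to $x\otimes1$ at $\Sigma$, and equal $x\otimes1$ when $IB=0$.
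\end{lemma}
\begin{proof}
For a finite $\Lambda$-module $M$, let $Y(M)$ be the Pontryagin dual of the finite group of classes in $H^1(K,(N\otimes M)^\vee)$ unramified outside $\Sigma$. The functor $Y$ is right exact by the vanishing noted above. So $Y(M)=Y(B)\otimes_BM$ if $\Lambda$ acts on $M$ through a finite quotient $B$. Choose $h_1,\dots,h_r\in\varprojlim Y(B)$ that lift generators of $Y(\FF_2)$. They generate every $Y(B)$.

Let $B=(\ZZ/2^n)[\Gamma']$ for a finite quotient $\Gamma'$ of $\Gamma$. Consider the sequence
\[
0\to N\otimes IB\to N\otimes B\to N/2^n\to0,
\]
with local conditions generated by $x\otimes1$ at $\Sigma$ and unramified elsewhere. The induced conditions on $N\otimes IB$ are zero at $\Sigma$. So $\CT(x,\cdot)$ is an element of $Y(IB)$. By naturality and compactness, there are $a_1,\dots,a_r\in I$ such that it equals $\sum_ih_i\otimes a_i$ for all $B$.

Let $J$ be generated by the $a_i$, by $\theta-\theta(1)$, and by their images under $\iota$. For $B/JB$ the obstruction vanishes. So the set of lifts of $x$ with the required local behaviour is finite and nonempty. Choose an element of the inverse limit of these sets.
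\end{proof}

Let $B$ be a finite $\Lambda$-algebra and $\fa\supseteq JB$ an ideal with $\fa^2=0$. Let $B^\iota$ be $B$ with its structure map composed with $\iota$. Give $N\otimes B$ the image of $H^1_f(K_v,N)\otimes B$ as local condition for $v\in\Sigma$, and the unramified condition elsewhere. For $\lambda\in\Hom(\fa,\QQ/\ZZ)$, the pairing $\lambda\circ b$ defines a map $\lambda_*\colon N\otimes B^\iota/\fa\to(N\otimes\fa)^\vee$. It respects the local conditions by isotropy. Define $f_B\in\fa$ by
\begin{equation}\label{E:f}
\lambda(f_B)=\CT(x_{B/\fa},\lambda_*x_{B^\iota/\fa}).
\end{equation}
These elements are natural in $(B,\fa)$. Passing to the limit over the finite quotients of $\Lambda/J^2$, we obtain an $f\in J$ whose image in each $B$ is $f_B$.

\begin{lemma}\label{L:f}
We have $\iota f\equiv f\pmod{J^2}$. If $\chi$ is quadratic and $\chi(J)\subseteq2^a\ZZ_2$, then $\theta(\chi)f(\chi)\equiv0\pmod{2^{2a}}$.
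\end{lemma}
\begin{proof}
Extend $\lambda$ to $B$. Since $\fa^2=0$, the pairing $\lambda\circ b$ maps the exact sequence for $B^\iota$ to the dual of the sequence for $B$. Duality, naturality and the symmetry of $b$ give $f_{B^\iota}=f_B$. This proves the first claim.

For the second, take $B=\ZZ/2^{2a}$ with action $\chi$, and $\fa=2^aB$. The Selmer groups of $N\otimes B$ and $N\otimes B/\fa$ are the $2^{2a}$-torsion and the $2^a$-torsion of $\Sel(N\otimes\chi)$. The map between them is multiplication by $2^a$. By (\ref{E:div}), the class $\theta(\chi)x_{B/\fa}$ lies in its image, and hence in the left kernel of $\CT$.
\end{proof}

We now regard the elements of $\Lambda$ as measures on $\Gamma$.

\begin{lemma}\label{L:moment}
Let $j\ge4$ be even. Let $\psi_1,\dots,\psi_{j-1}\colon\Gamma\to\ZZ/4$ be surjections, each totally ramified at a place where the others are unramified. Suppose that
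\[
\Lambda\to B_0:=(\ZZ/4)[\epsilon_1,\dots,\epsilon_{j-1}]/(\epsilon_1^2,\dots,\epsilon_{j-1}^2),\qquad\gamma\mapsto\prod_i(1+\psi_i(\gamma)\epsilon_i),
\]
kills $J$. Then for any $m\ge2$ there is a $\psi\colon\Gamma\to\ZZ/2^m$ with $\int\psi_1\cdots\psi_{j-1}\psi\,df\equiv2\pmod4$.
\end{lemma}
\begin{proof}
It suffices to make the integral nonzero modulo $4$, since we can double $\psi$. Put $M:=N\otimes B_0$ and $M':=N\otimes B_0^\iota$. Pair them into $\mu_4$ by taking the coefficient of $\epsilon_1\cdots\epsilon_{j-1}$ in $b$. Let $u$ be a cocycle representing $x_{B_0}$. Changing the signs of the $\epsilon_i$ gives a cocycle $u'$ representing $x_{B_0^\iota}$.

The class of $c:=u\cup u'$ is locally trivial. At $\Sigma$ this holds because both classes are constant in the $\epsilon_i$. Elsewhere the classes are unramified or zero. By the Hasse principle for the Brauer group, $c=de$ for a cochain $e$ with values in $\mu_4$. Choose $\Sigma'$ as in Lemma~\ref{L:chars}, so large that $M$, $u$ and $e$ factor through a finite Galois extension unramified outside $\Sigma'$.

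\emph{The integral as a symbol.} Take $q$ and $\psi$ as in Lemma~\ref{L:chars}. The integral is computed by (\ref{E:f}) for $B=B_0[\epsilon_j]/(\epsilon_j^2)$ and $\fa=\epsilon_jB$, where the action has the further factor $1+\psi\epsilon_j$. In (\ref{E:CT}) take $\tilde u=u$. Then $d\tilde u=(\psi\cup u)\epsilon_j$, so we may take $\epsilon=-\psi\cup e$.

At $v\in\Sigma'$ we have $\psi=0$ and may take $u_v=u$. Outside $\Sigma'\cup\{q\}$ everything is unramified. So only $q$ contributes. Let $\phi$ be a Frobenius element at $q$. There we have $u=dn$ with $n:=(\phi-1)^{-1}u(\phi)$, and we take $u_q=u+(\psi\cup n)\epsilon_j$. The local term is $\psi\cup(e-n\cup u')$. The second factor is an unramified cocycle in $\mu_4$, and $\psi$ is totally ramified. By local duality, the integral is nonzero if and only if
\[
s(\phi):=e(\phi)-\big\langle(\phi-1)^{-1}u(\phi),u'(\phi)\big\rangle\neq0.
\]

\emph{The symbol is not constant.} Let $G_0\subseteq G_K$ be the subgroup acting trivially on $M$, $M'$ and $L(E[2],\mu_{2^m})$. Choose inertia elements $s_i$ at silent places with $\psi_k(s_i)=\delta_{ik}$. Then $s_i$ acts on $M$ as $1+\epsilon_i$. So the $G_K$-stable group $u(G_0)$ is a $B_0$-module. Since $u$ is locally a coboundary at silent places, $u(s_i)=\epsilon_in_i$ for some $n_i\in M$. For $g\in G_K$, we have $[s_i,g]\in G_0$ and
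\[
u([s_i,g])=\epsilon_i\big(u(g)-(g-1)n_i\big).
\]
By (\ref{E:min}) and Nakayama's lemma, $u(G_0)\supseteq\epsilon_iM$.

Choose $y,y'\in N$ with $b(y,y')$ a generator. Take $g,h\in G_0$ with $u(g)=\epsilon_1y$ and $u(h)=\epsilon_2\cdots\epsilon_{j-1}y'$. As $j$ is even and $b$ is symmetric, $c(g,h)=b(y,y')=-c(h,g)$. The commutator $z:=[g,h]$ thus satisfies
\[
u(z)=u'(z)=0,\qquad e(z)=c(h,g)-c(g,h)\neq0.
\]
It is trivial on $K_m$, which is abelian over $K(\mu_{2^m})$. We have $s(z\phi_0)=s(\phi_0)+e(z)$, so $s$ is nonzero at $\phi_0$ or at $z\phi_0$. The Chebotarev density theorem supplies the required $q$.
\end{proof}

\subsection{A cube of twists}
Let $c$ be the $2$-adic valuation of $\theta(1)$, and fix an even $j\ge c+4$. Put
\[
B:=(\ZZ/2^{2j})[t_1,\dots,t_j]/\mathfrak t^{2j},\qquad\mathfrak t:=(t_1,\dots,t_j).
\]
Fix $m\ge2$ with $(1+t_i)^{2^m}=1$ in $B$. Characters $\psi_1,\dots,\psi_j\colon\Gamma\to\ZZ/2^m$ define a map $\Lambda\to B$ by $\gamma\mapsto\prod_i(1+t_i)^{\psi_i(\gamma)}$.

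\begin{lemma}\label{L:cube}
There are $\psi_1,\dots,\psi_j$ for which $J$ maps into $\mathfrak t^j$ and $\int\psi_1\cdots\psi_j\,df\not\equiv0\pmod4$.
\end{lemma}
\begin{proof}
Fix a finite set of generators of $J$ and a large integer $s$. For each $i<j$ choose characters $\psi_{i1},\dots,\psi_{is}$ onto $\ZZ/2^m$ such that
\begin{itemize}
\item each $\psi_{ik}$ is totally ramified at a place where all the others are unramified;
\item $\int\prod_{i\in P}\psi_{ik_i}\,da\equiv0\pmod4$ for all generators $a$, nonempty $P\subseteq\{1,\dots,j-1\}$ and indices $k_i$.
\end{itemize}
They can be chosen one at a time. At each step the second condition defines a subgroup of finite index, which contains the difference of two new characters from Lemma~\ref{L:chars}.

Lemma~\ref{L:moment} applies whenever each $\psi_i$ with $i<j$ is a nonzero combination of the $\psi_{ik}$ with coefficients in $\{0,\pm1\}$. Let $(\psi_{jk})_k$ list one resulting character for each such tuple. For vectors $y_1,\dots,y_j$ with entries in $\{0,1\}$, put
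\[
\psi_i:=\sum_ky_{ik}\psi_{ik},\qquad D(y):=\int\psi_1\cdots\psi_j\,df\in\ZZ/4.
\]
Let $\mathcal A$ be the set of $y$ for which $J$ maps into $\mathfrak t^j$. It contains $0$.

The set $\mathcal A$ is cut out by congruences $P(y)\equiv0\pmod{2^{2j}}$, one for each generator of $J$ and each monomial $t^\alpha$ of degree less than $j$. Here $P$ is an integer polynomial of degree less than $j$ that involves only the $y_i$ with $\alpha_i>0$. The congruence says that $\binom{P(y)}{2^e}$ is even for all $e<2j$. So the indicator function of $\mathcal A$ is a nonzero polynomial function over $\FF_2$, of degree at most some $d$ independent of $s$. Such a function is nonzero on a proportion at least $2^{-d}$ of all points.

Each congruence omits at least one $y_i$. So $1_{\mathcal A}=\prod_iA_i$, where $A_i$ is an indicator function independent of $y_i$. Applying Cauchy--Schwarz $j-1$ times gives
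\[
\Big|\EE_y\,1_{\mathcal A}(y)\sqrt{-1}^{\,D(y)}\Big|^{2^{j-1}}\le\EE_{(y_i,y_i')_{i<j}}\Big|\EE_{y_j}\sqrt{-1}^{\,D(y_1-y_1',\dots,y_{j-1}-y_{j-1}',y_j)}\Big|,
\]
where $D$ is extended multilinearly. If $y_i\neq y_i'$ for all $i<j$, then some entry of $y_j$ has coefficient $2$, and the inner average vanishes. So the right side is at most $(j-1)2^{-s}$. For large $s$, it follows that $D$ cannot vanish on all of $\mathcal A$.
\end{proof}

Take characters as in Lemma~\ref{L:cube}, and let $\sum_\alpha f_\alpha t^\alpha$ be the image of $f$ in $B$. With $\mathbf1:=(1,\dots,1)$, we have $f_{\mathbf1}\not\equiv0\pmod4$. Since $J^2$ maps to $0$, Lemma~\ref{L:f} shows that this image is invariant under the simultaneous substitution $t_i\mapsto-t_i+t_i^2-\cdots$. Let $e_i$ be the $i$-th unit vector. Comparing coefficients of $t^{\mathbf1+e_i}$ gives $f_{\mathbf1}=-2f_{\mathbf1+e_i}$.

For $P\subseteq\{1,\dots,j\}$, the character $\chi_P:=\prod_{i\in P}(-1)^{\psi_i}$ corresponds to setting $t_i=-2$ for $i\in P$ and $t_i=0$ otherwise. Hence
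\[
\sum_P(-1)^{|P|}f(\chi_P)\equiv2^j\Big(f_{\mathbf1}-2\sum_if_{\mathbf1+e_i}\Big)=2^j(j+1)f_{\mathbf1}\not\equiv0\pmod{2^{j+2}}.
\]
On the other hand $\chi_P(J)\subseteq2^j\ZZ_2$, so $\theta(\chi_P)$ has valuation $c$. By Lemma~\ref{L:f}, every $f(\chi_P)$ is divisible by $2^{2j-c}$, and hence by $2^{j+2}$. This contradiction proves Theorem~\ref{T:twist}. \qed

\section{Proof of Theorem~\ref{T:parity}}

\subsection{Reduction to dihedral representations}
The extension $K(E[2])/K$ is cyclic of degree $3$. A cyclic cubic extension changes neither the root number nor the parity of the $2^\infty$-Selmer corank. The $2$-parity conjecture holds for curves with a $2$-isogeny \cite{DD11}, so it holds for $E$ over every subfield of $L$ containing $K$. Also $X(E/L)$ is self-dual \cite{DD09}, so the theorem holds for representations of the form $\rho\oplus\rho^*$.

By Serre's induction theorem \cite{Ser}, every orthogonal representation is an integer combination of representations induced from characters of order at most $2$, from sums $\chi\oplus\chi^{-1}$, and from two-dimensional dihedral representations. It therefore suffices to take a quadratic extension $F'/F$ with $K\subseteq F\subset F'\subseteq L$ and a dihedral representation $\rho_\chi=\Ind_{F'}^F\chi$ of $\Gal(L/F)$, and to prove the theorem over $F$ for $\rho_\chi-\rho_1$.

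\subsection{A local formula}
Put $\OO:=\ZZ_2[\chi,\zeta_3]$, with residue field $k$. A bar denotes reduction to $k$. Realize $\rho_\chi$ on a hyperbolic plane over $\OO$ whose two isotropic lines are permuted. Then $N:=T\otimes\rho_\chi$ has a perfect alternating pairing. It is a sum $W\oplus W'$ of Lagrangian sublattices permuted by $G_F$. We have $E[2]\otimes k=\eta\oplus\eta^{-1}$ for a cubic character $\eta$, and correspondingly $\bar N=\bar N^+\oplus\bar N^-$.

The function $u+u'\mapsto\langle u,u'\rangle$, for $u\in W$ and $u'\in W'$, is an invariant quadratic refinement on $N/2N$. Apply \S\ref{SS:CT} to the traces of the pairing against all generators of the inverse different. Since units generate $\OO$ additively, we get a nondegenerate alternating $\OO$-bilinear pairing on the Selmer group modulo divisible elements. Hence
\[
\langle\rho_\chi,X(E/L)\rangle\equiv\dim_k\Sel(\bar N)\pmod2,
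\]
where the local condition $\calF_v$ for $\bar N$ is the image of $H^1_f(F_v,N)$.

Consider the central extension of $N$ by $\OO(1)$ generated by copies of $W$ and $W'$ with commutators $\langle u,u'\rangle$. It is $G_F$-equivariant. Its connecting map gives a quadratic form on $H^1(F_v,N)$ that refines the Tate pairing up to sign, cf.~\cite[\S2]{PR}. The same construction gives a compatible $k$-valued form on $H^1(F_v,\bar N)$.

The subspace $\calF_v$ is Lagrangian for this form. Indeed, twice the integral form vanishes on $H^1_f$, and $H^2(F_v,\OO(1))$ is torsion-free. For any stable line $l\subset E[2]\otimes k$, the subspace $H^1(F_v,l\otimes\bar\rho_\chi)$ is also Lagrangian, since $l\otimes\bar\rho_\chi$ lifts equivariantly to the central extension. In particular this applies to $Z_v:=H^1(F_v,\bar N^+)$.

The Lagrangians of a split quadratic space fall into two families, so any three satisfy
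\begin{equation}\label{E:three}
\dim(A\cap B)+\dim(B\cap C)+\dim(C\cap A)\equiv\dim A\pmod2.
\end{equation}
For a large finite set $\Sigma$ of places of $F$, apply this to $\bigoplus_\Sigma\calF_v$, to $\bigoplus_\Sigma Z_v$, and to the image of $H^1(G_{F,\Sigma},\bar N)$. The last is Lagrangian by reciprocity and Poitou--Tate duality. We obtain
\[
\dim\Sel(\bar N)\equiv h^1(G_{F,\Sigma},\bar N^+)+\dim\Sha^1_\Sigma(\bar N^-)+\sum_{v\in\Sigma}\big(\dim Z_v+\dim(\calF_v\cap Z_v)\big).
\]
The Greenberg--Wiles formula for $\bar N^+$ turns this into
\begin{equation}\label{E:delta}
\langle\rho_\chi,X(E/L)\rangle\equiv\sum_{v\in\Sigma}\delta_v(\chi)\pmod2,\qquad\delta_v(\chi):=\dim(\calF_v\cap Z_v)-h^0(F_v,\bar N^+).
\end{equation}

\subsection{The local terms}
By (\ref{E:delta}), it remains to prove that
\begin{equation}\label{E:local}
(-1)^{\delta_v(\chi)-\delta_v(1)}=w_v(E,\rho_\chi)/w_v(E,\rho_1).
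\end{equation}
Note that $\rho_\chi$ and $\rho_1$ have the same dimension and determinant.

Suppose that $v$ splits in $F'$. Then the right side is $1$, and we claim that $\delta_v(\chi)$ is even. If $v$ is infinite, this holds because $W\cong W'$ locally. If $v$ is finite, let $d=[F_v:\QQ_2]$ when $v\mid2$, and $d=0$ otherwise. Write $\calF_v=A\oplus A^\perp$ and $Z_v=B\oplus B^\perp$ with $A,B\subseteq H^1(F_v,\bar W)$. Then
\[
\dim(\calF_v\cap Z_v)\equiv\dim A+\dim B-h^1(\bar W)=\dim A-h^1(\eta^{-1}\bar\chi).
\]
The claim follows from $\dim A=h^0(\bar W)+d$, from $h^1(\eta^{-1}\bar\chi)\equiv d$, and from $h^0(\bar W)=h^0(\bar N^+)$.

Now suppose that $v$ does not split. If its decomposition group in $\Gal(L/F)$ is cyclic, then a generator acts on $\rho_\chi$ as a reflection. So $\rho_\chi\cong\rho_1$ locally and (\ref{E:local}) holds. Otherwise $v$ lies over a place of type (a), (b) or (c). By Shapiro's lemma we may compute cohomology over $F'_v$.

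In type (a), the lattice $T\otimes\OO$ is the sum of two Frobenius eigenlines lifting $\eta^{\pm1}$. So $\calF_v$ decomposes accordingly. Its part in $Z_v$ has dimension $h^0(\bar N^+)$. Thus $\delta_v(\chi)=0$, in agreement with \S\ref{SS:root}.

In types (b) and (c), let $0\to T_1\to T\to T_2\to0$ be the usual filtration. Here $T_2$ is unramified of infinite order in type (b), and $T_2=\psi$ in type (c). The action on $E[2]$ is locally trivial, since it has odd order and fixes a line. The line $\bar T_1$ is defined over $\FF_2$, so it differs from the $\eta$-line. Apply (\ref{E:three}) to $\calF_v$, $Z_v$ and $H^1(\bar T_1\otimes\bar\chi)$. We find that $\dim(\calF_v\cap Z_v)$ has the parity of the dimension of the image of $\calF_v$ in $H^1(\bar T_2\otimes\bar\chi)$.

The group $H^1_f(T\otimes\chi)$ is the preimage of the torsion subgroup of $H^1(T_2\otimes\chi)$. If $T_2\otimes\chi$ is trivial, that torsion subgroup is zero and $h^0(\bar N^+)=1$. So $\delta_v(\chi)$ is odd.

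If $T_2\otimes\chi$ is nontrivial, then by local duality $H^2(T_1\otimes\chi)$ is killed by $2^m$ in type (b), and by $2$ in type (c). The filtration splits modulo that power of $2$, so the connecting map $H^1(T_2\otimes\chi)\to H^2(T_1\otimes\chi)$ is zero. The image of $\calF_v$ is thus the reduction of the whole torsion subgroup. It has dimension $h^0(\bar\chi)=h^0(\bar N^+)$, so $\delta_v(\chi)$ is even.

Hence $\delta_v(\chi)$ is even in type (b) and has the parity of $\langle\rho_\chi,\psi\rangle$ in type (c). By (\ref{E:root}), this proves (\ref{E:local}). \qed

\section{Proof of Theorems~\ref{T:all} and \ref{T:ell}}

\subsection{Proof of Theorem~\ref{T:all}}
We may enlarge $L$ so that $L/K$ is Galois and nontrivial. Choose a totally imaginary quadratic extension $K'/K$ not contained in $L$, and a large prime $\ell$ that splits completely in $LK'$. Apply Theorem~\ref{T:jac} to $LK'/K'$.

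The field $F=K'(\zeta_\ell)$ has degree $2(\ell-1)$ over $K$ and is linearly disjoint from $L$. So $A:=\operatorname{Res}_{F/K}J_n$ has dimension $(\ell-1)^2$ and
\[
A(L)=J_n(FL)=J_n(F)=A(K).
\]
This group has rank $1$ over $\ZZ[\zeta_\ell]$. We can give $A$ an arbitrarily large bad prime, so we obtain infinitely many isogeny classes. \qed

\subsection{Heegner points}
\begin{lemma}\label{L:heegner}
In the setting of Theorem~\ref{T:twist}, suppose that $K$ is totally real and that $E$ is modular, has analytic rank $1$ and has a multiplicative place. If $\Sigma$ is large enough, then there is a $\theta\in\Lambda$ with $\theta(1)\neq0$ such that $E^\chi(K)$ is infinite for every quadratic $\chi$ with $\theta(\chi)\neq0$.
\end{lemma}
\begin{proof}
Consider the CM quadratic extensions $k/K$ in which all bad places split, except that one multiplicative place is inert when $[K:\QQ]$ is even. They satisfy $w(E/k)=-1$. By \cite[Theorem~B]{FH} we can choose $k$ so that the twist $E^k$ has $L(E^k,1)\neq0$. Then $E^k(K)$ is finite by \cite[Theorem~A]{Zha}, and $L'(E/k,1)\neq0$.

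The Gross--Zagier formula \cite[\S1.3]{YZZ} gives a Shimura curve of some level $U$, a map from it to $E$, and a nontorsion Heegner point. Write $\varphi(g)\in E(k^{\rm ab})$ for the image of the CM point indexed by a finite ad\`elic element $g$. After multiplying by an integer, we may assume that $\varphi$ is invariant under the centre. Let hats denote finite ad\`eles and put $C:=\hat k^\times\cap U$. The Heegner point is
\[
y=\sum_{t\in\hat k^\times/k^\times\hat K^\times C}\varphi(t)\in E(k).
\]
Its trace $Y\in E(K)$ has infinite order, since $E^k(K)$ is finite. Take $\Sigma$ so large that outside it $k$ is unramified, $U_v=\operatorname{GL}_2(\OO_v)$, and $C_v$ is the full unit group.

Let $F/K$ be a finite multiquadratic extension cut out by $\Gamma$. At each place $v$ ramified in $F$, the group $C_v$ permutes the cosets defining the Hecke operator at $v$. If $v$ is inert in $k$, there is one orbit. If $v$ splits, there are two fixed cosets, represented by uniformizers in $k_v^\times$, and one other orbit. Choose $h_v$ in the nontrivial orbit and put $h:=\prod h_v$.

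The stabilizer $C_h\subseteq C$ of $hU$ has component $(\OO_v+\varpi_v\OO_{k,v})^\times$ at these places. The norms of its elements are squares there. So $kF$ lies in the class field $H$ of $k^\times\hat K^\times C_h$, and $\varphi(h)\in E(H)$. Sum $\varphi(tuh)$ over $u\in C/C_h$ and over representatives $t$ as above. The result is an integer multiple of $\operatorname{Tr}_{H/k}\varphi(h)$. By the Hecke relations it also equals, up to torsion,
\[
\prod_{v\text{ inert}}a_v\prod_{v\text{ split}}(a_v-2)\cdot y,
\]
where $a_v$ is the trace of Frobenius. Each $a_v$ is odd because $v$ is silent, and $E(k)[2]=0$. Therefore $Y=\operatorname{Tr}_{F/K}Y_F$ for some $Y_F\in E(F)\otimes\ZZ_2$.

Fix a functional $\lambda\colon E(K)\otimes\ZZ_2\to\ZZ_2$ with $\lambda(Y)\neq0$. As $E(F)[2]=0$, the submodule $E(K)\otimes\ZZ_2$ is saturated in $E(F)\otimes\ZZ_2$. So $\lambda$ extends to a functional $\lambda_F$. By compactness we can choose the $Y_F$ compatibly with traces and the $\lambda_F$ compatibly with restriction. The elements
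\[
\sum_{\gamma\in\Gal(F/K)}\lambda_F(\gamma Y_F)\,\gamma
\]
are then the images of a single $\theta\in\Lambda$, and $\theta(1)=\lambda(Y)$. If $\theta(\chi)\neq0$, then $\sum_\gamma\chi(\gamma)\gamma Y_F\neq0$, so $E^\chi(K)$ is infinite.
\end{proof}

\subsection{Proof of Theorem~\ref{T:ell}}
Let $\widetilde L$ be the Galois closure of $L/K$, and take $S$ and $\tau$ as in (\ref{E:tau}). The curves with square discriminant and $j\neq0,1728$ are the quadratic twists of a standard curve with $j=1728+t^2$. So they satisfy weak approximation. We can therefore choose such a curve $E/K$, with $j$ outside any given finite set, subject to the following open conditions.
\begin{itemize}
\item At $v\in S$, it is the twist of a Tate curve by $\psi_v$.
\item At each other finite place ramified in $\widetilde L$, it has type (a) or (b).
\item At some odd place split in $\widetilde L$, it has type (a).
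\item At two odd unramified places of different residue characteristics, it is a ramified twist of a Tate curve.
\item It is a Tate curve at an odd unramified place $v_g$ with Frobenius $g$ for each $g\in G$, and at one further unramified place.
\end{itemize}
All these places are taken to be distinct. Each condition is compatible with a square discriminant. For Tate curves, take a square parameter. For type (a), lift an irreducible cubic over the residue field. For type (b), approximate the curve of conductor $49$ and discriminant $-7^3$. Its $2$-adic Tate module splits over $\QQ_2$, since it has complex multiplication by $\QQ(\sqrt{-7})\subset\QQ_2$.

The third condition gives $E(\widetilde L)[2]=0$. The fourth then shows that $E(\widetilde L)$ is torsion-free. The curve has no complex multiplication. If $K$ is totally real, we may assume that $E$ is modular, since only finitely many $j$-invariants are not \cite[Theorem~5]{FLS}.

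By \S\ref{SS:root}, the sign $w(E,\rho)(-1)^{\langle\rho,\tau\rangle}$ of an orthogonal $\rho$ depends only on $\dim\rho$ and $\det\rho$. So it equals $\prod_{g\in P}(-1)^{\dim\rho^g}$ for some subset $P\subseteq G$. Twist by a quadratic character $\chi$ that is ramified at the $v_g$ with $g\in P$, and trivial at all other places that are infinite, bad or ramified in $\widetilde L$. Each local root number is multiplied by $\chi_v(-1)^{\dim\rho}$. By (\ref{E:root}), there is a further factor $(-1)^{\dim\rho^g}$ at each $v_g$ with $g\in P$. By the product formula, we may therefore assume that
\begin{equation}\label{E:signs}
w(E,\rho)=(-1)^{\langle\rho,\tau\rangle}\quad\text{for all orthogonal $\rho$.}
\end{equation}
Further twists that are trivial at all infinite, bad and ramified places, and at the places chosen above, preserve (\ref{E:signs}) and the local conditions.

In particular $w(E)=-1$. If $K$ is totally real, then \cite[Theorem~B]{FH} gives such a twist of analytic rank $1$. Replace $E$ by it, and take $\theta$ from Lemma~\ref{L:heegner}. For other $K$, take $\theta=1$. Now replace $E$ by the twist given by Theorem~\ref{T:twist} for $\widetilde L/K$, with $\Sigma$ containing all the places above.

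The representation $X(E/\widetilde L)$ is self-dual \cite{DD09} and has no nonzero invariant alternating form. Over $\overline\QQ_2$ it is therefore a sum of distinct irreducible orthogonal representations. By Theorem~\ref{T:parity} and (\ref{E:signs}), it contains $\rho$ exactly when $\langle\rho,\tau\rangle$ is odd. So it contains the trivial representation once and no member of $\Pi$. Hence the $2^\infty$-Selmer groups over $K$ and $L$ both have corank $1$, and $E(L)\otimes\QQ=E(K)\otimes\QQ$. Since $E(\widetilde L)$ is torsion-free, we have $E(L)=E(K)$. Twisting does not change the $j$-invariant, so this proves (ii).

If $K$ is totally real, then $E(K)$ is infinite by Lemma~\ref{L:heegner}. Thus $E(L)=E(K)\cong\ZZ$. The rank over $L$ equals the Selmer corank, so $\Sha(E/L)[2^\infty]$ is finite. This proves (i). \qed

\begin{thebibliography}{ABHS}
\bibitem[ABHS]{ABHS} L.~Alp\"oge, M.~Bhargava, W.~Ho and A.~Shnidman, \emph{Rank stability in quadratic extensions and Hilbert's tenth problem for the ring of integers of a number field}, arXiv:2501.18774.
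\bibitem[BT]{BT} A.~Burungale and Y.~Tian, \emph{A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem}, arXiv:2611.11566.
\bibitem[DD09]{DD09} T.~Dokchitser and V.~Dokchitser, \emph{Self-duality of Selmer groups}, Math. Proc. Cambridge Philos. Soc. \textbf{146} (2009).
\bibitem[DD11]{DD11} T.~Dokchitser and V.~Dokchitser, \emph{Root numbers and parity of ranks of elliptic curves}, J. Reine Angew. Math. \textbf{658} (2011).
\bibitem[FH]{FH} S.~Friedberg and J.~Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. \textbf{142} (1995).
\bibitem[FLS]{FLS} N.~Freitas, B.~V.~Le Hung and S.~Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. \textbf{201} (2015).
\bibitem[Kai]{Kai} W.~Kai, \emph{Linear patterns of prime elements in number fields}, arXiv:2306.16983.
\bibitem[KL]{KL} D.~Kriz and C.~Li, \emph{Goldfeld's conjecture and congruences between Heegner points}, Forum Math. Sigma \textbf{7} (2019).
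\bibitem[KMR]{KMR} Z.~Klagsbrun, B.~Mazur and K.~Rubin, \emph{Disparity in Selmer ranks of quadratic twists of elliptic curves}, Ann. of Math. \textbf{178} (2013).
\bibitem[KP]{KP} P.~Koymans and C.~Pagano, \emph{Hilbert's tenth problem via additive combinatorics}, arXiv:2412.01768.
\bibitem[Mor]{Mor} A.~Morgan, \emph{Hasse principle for Kummer varieties in the case of generic $2$-torsion}, arXiv:2309.02374.
\bibitem[MR]{MR} B.~Mazur and K.~Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. \textbf{181} (2010).
\bibitem[MS]{MS} A.~Morgan and A.~Smith, \emph{The Cassels--Tate pairing for finite Galois modules}, arXiv:2103.08530.
\bibitem[PR]{PR} B.~Poonen and E.~Rains, \emph{Self cup products and the theta characteristic torsor}, Math. Res. Lett. \textbf{18} (2011).
\bibitem[Roh]{Roh} D.~Rohrlich, \emph{Galois theory, elliptic curves, and root numbers}, Compositio Math. \textbf{100} (1996).
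\bibitem[Sch]{Sch} E.~Schaefer, \emph{Computing a Selmer group of a Jacobian using functions on the curve}, Math. Ann. \textbf{310} (1998).
\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Conducteurs d'Artin des caract\`eres r\'eels}, Invent. Math. \textbf{14} (1971).
\bibitem[Smi]{Smi} A.~Smith, \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.
\bibitem[YZZ]{YZZ} X.~Yuan, S.-W.~Zhang and W.~Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Studies \textbf{184}, 2013.
\bibitem[Zha]{Zha} S.-W.~Zhang, \emph{Heights of Heegner points on Shimura curves}, Ann. of Math. \textbf{153} (2001).
\bibitem[Zyw25]{Z25} D.~Zywina, \emph{Rank one elliptic curves and rank stability}, arXiv:2505.16960.
\bibitem[Zyw26]{Z26} D.~Zywina, \emph{On the infinitude of elliptic curves over a number field with prescribed small rank}, arXiv:2602.10865.
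\end{thebibliography}
\end{document}
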